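\documentclass[reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\partial\overline{\partial}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\rk}{\mathrm{rk}}
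\newcommand{\End}{\mathrm{End}}

\title[Complete families of hyperkähler manifolds]{Automatic polarization and hyperbolicity for complete families of hyperkähler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider smooth families of hyperkähler manifolds over a projective base, with no polarization and no Kähler assumption on the total space. We prove that if the variation is at least two, then a non-zero class of non-negative Beauville-Bogomolov square stays of type $(1,1)$ under all parallel transports. In particular, the Hodge bundle is semi-positive, and a twistor family is never contained in such a family. We deduce Viehweg's hyperbolicity conjecture for unpolarized hyperkähler families over projective bases of dimension at least two, and we answer a question of Philippe for all compact bases. The proof compares the Hodge metric with a pluriharmonic metric by means of a maximum principle.
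\end{abstract}

\maketitle

\section{Introduction}

Let $\pi:\mathcal X\to B$ be a smooth proper family of compact Kähler manifolds with trivial canonical bundle. Its \emph{variation} $\Var(\pi)$ is the generic rank of the Kodaira-Spencer map. When $\pi$ is polarized, its existence strongly constrains $B$. The Hodge bundle $\pi_*K_{\mathcal X/B}$ is semi-positive for the $L^2$ metric \cite{Gri}. If $B$ is projective and $\Var(\pi)=\dim B$, then $B$ is of general type, as conjectured by Viehweg (see \cite{PS}). If the Kodaira-Spencer map is everywhere injective, then $B$ is Kobayashi hyperbolic \cite{GS,Deng}.

For hyperkähler manifolds, all three statements fail without a polarization: the twistor family has base $\PP^1$ and negative Hodge bundle. In fact, every holomorphic map from a curve to the period domain is the period map of a family. This is due to Greb and Schwald \cite{GrSc} for K3 surfaces over compact curves, and to Philippe \cite{Phi} in general. Philippe also proved that the Kobayashi pseudo-distance of the marked moduli space vanishes on each component, even if it is computed only with disks on which the Hodge bundle is positive. His work was motivated by the following question.

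\begin{ques}[{\cite[Question 1.1]{Phi}}]\label{question}
Suppose that a family of hyperkähler manifolds has everywhere injective Kodaira-Spencer map and positively curved Hodge bundle. Must its base be Brody or Kobayashi hyperbolic?
\end{ques}

Little seems to be known about unpolarized families over compact bases of higher dimension. The closest result is due to Déev \cite{Deev}: if $B$ is compact and \emph{simply connected}, then $\Var(\pi)\leqslant1$, because the period domain contains no compact surface. For a general base, the period map is only defined on the universal cover $\tB$, and the monodromy group need not act properly on the period domain.

We show that, over projective bases, the phenomena displayed by twistor families occur only in variation one. Let $(\Lambda,q)$ be the Beauville-Bogomolov lattice of a fiber, and let $b_2$ be its rank. Over $\tB$, parallel transport identifies $\Lambda$ with the second cohomology of each fiber.

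\begin{thm}[Theorem \ref{thm real} + Proposition \ref{prop field}]\label{thm main}
Let $\pi:\mathcal X\to B$ be a smooth proper family of hyperkähler manifolds over a connected projective manifold. If $\Var(\pi)\geqslant2$, there is a non-zero class $\alpha\in\Lambda_\R$ which is of type $(1,1)$ at every point of $\tB$ and satisfies one of the following conditions:
\begin{enumerate}
\item[(i)] $q(\alpha)>0$, and $\alpha$ is defined over a real number field of degree at most $b_2/(\Var(\pi)+2)$;
\item[(ii)] $q(\alpha)=0$, and $\alpha$ is integral and monodromy invariant up to sign.
\end{enumerate}
\end{thm}

In case (i), the period map takes its values in a bounded symmetric domain, as it does for a polarized family. In case (ii), it takes its values in a bundle of affine lines over such a domain. These lines are the period curves of degenerate twistor deformations \cite{Ver}.

\begin{cor}\label{cor main}
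Let $\pi$ be a smooth proper family of hyperkähler manifolds over a connected projective manifold $B$.
\begin{enumerate}
\item If $\Var(\pi)\geqslant2$, the $L^2$ metric on the Hodge bundle is semi-positive.
\item If the period map is non-constant along some rational curve of $B$, then $\Var(\pi)=1$.
\item If the period point of some fiber is orthogonal to no non-zero class with algebraic coordinates, then $\Var(\pi)\leqslant1$. This applies to a very general hyperkähler manifold in each deformation type.
\end{enumerate}
\end{cor}

Next, we obtain Viehweg's conjecture without a polarization, in every dimension where twistor families do not rule it out.

\begin{thm}\label{thm hyp}
Let $\pi$ be a smooth proper family of hyperkähler manifolds over a connected projective manifold $B$, with $\Var(\pi)=\dim B\geqslant2$.
\begin{enumerate}
\item The manifold $B$ is of general type, and all its entire curves lie in one proper algebraic subset.
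\item If the Kodaira-Spencer map is everywhere injective, then every entire curve in $B$ lies in a smooth elliptic curve along which the Hodge bundle is flat. In case (i) of Theorem \ref{thm main} there is no entire curve, and $B$ is Kobayashi hyperbolic.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor question}
A compact complex manifold carrying a family of hyperkähler manifolds with positively curved Hodge bundle is Kobayashi hyperbolic.
\end{cor}

This settles Question \ref{question} for compact bases. We make no claim about non-compact ones. All the proofs use only the variation of Hodge structures on $H^2$. In Section \ref{section examples} we show, in that setting, that case (ii) is needed and that the main theorem fails over curves and over some compact non-Kähler manifolds.

\medskip

The proof of Theorem \ref{thm main} goes as follows. We reduce to the case where $B$ is a surface. By Corlette's theorem \cite{Cor}, the local system, or a suitable quotient of it, has a pluriharmonic metric. Let $\lambda$ be the ratio of this metric to the Hodge metric on the line $H^{2,0}$. Comparisons of this kind are classical in uniqueness proofs for harmonic metrics. Here $\lambda$ is not plurisubharmonic, but its Levi form has at most one negative eigenvalue. In Section \ref{section comparison} we deduce a strong maximum principle along certain curves, among which are those cut out by the ``Cauchy divisors'' of \cite{Deev}. It shows that, unless $\lambda$ is identically equal to its trivial lower bound, its maximum set is a union of disjoint complex curves, each mapped into a projective line. In Section \ref{section max} we prove that no such set exists, by a different argument for each possible real dimension. In Section \ref{section polarization}, the equality of the two metrics and Bogomolov's inequality produce the class $\alpha$. The applications are proved in Section \ref{section hyp}.

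\section{Preliminaries}

\subsection{Variations of Hodge structures of K3-type}

Let $V$ be a real vector space with a symmetric bilinear form $q$ of signature $(3,p)$. We extend $q$ bilinearly to $V_\C$ and set $h(x,y):=q(x,\overline y)$. We write $q(x)$ for $q(x,x)$, and similarly for other forms. The symbol $\perp$ always refers to $q$. The period domain is
\[D:=\{[\sigma]\in\PP(V_\C)\mid q(\sigma)=0,\ h(\sigma)>0\}.\]
A point $[\sigma]\in D$ determines a positive plane $P\subset V$ with $P_\C=\C\sigma\oplus\C\overline\sigma$. The space $P^\perp$ of real $(1,1)$-classes has signature $(1,p)$.

\begin{df}
Let $B$ be a connected complex manifold and $\Gamma:=\pi_1(B)$. A \emph{variation of Hodge structures (VHS) of K3-type} on $B$ is a representation $\rho:\Gamma\to\mathrm O(V)$ together with an equivariant holomorphic map $f:\tB\to D$. It is \emph{integral} if $\rho$ preserves a lattice $\Lambda\subset V$ on which $q$ is integral. We denote by $\rk f$ the generic rank of $f$. The \emph{span} of the VHS is the smallest subspace $T\subset V$ such that $f(\tB)\subset\PP(T_\C)$.
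\end{df}

The span is $\Gamma$-invariant and is unchanged by finite étale covers of $B$. The letter $\sigma$ will denote a local holomorphic lift of $f$ to $V_\C$. The lines $\C\sigma$ form the \emph{Hodge bundle} $\LL$ on $B$, whose curvature is $\omega:=-i\ddbar\log h(\sigma)$. Along a holomorphic disk with coordinate $z$, one has
\begin{equation}\label{eq curvature}
\omega=-\frac{h\big((\sigma')^{1,1}\big)}{h(\sigma)}\,i\,dz\wedge d\overline z,\qquad (\sigma')^{1,1}:=\sigma'-\frac{h(\sigma',\sigma)}{h(\sigma)}\,\sigma\in P^\perp_\C .
\end{equation}
Suppose that $\sigma$ and $\sigma'$ are orthogonal to some $w\in V$ with $q(w)>0$. Since $(P\oplus\R w)^\perp$ is negative definite, this form is non-negative, and it vanishes only where the derivative of $f$ along the disk does. For a space of signature $(2,m)$, the same definitions give two copies of a bounded symmetric domain, on which $\omega$ is a positive multiple of the Bergman metric.

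By a hyperkähler manifold we mean a compact, simply connected Kähler manifold whose space of holomorphic two-forms is spanned by a symplectic form. A smooth proper family $\pi$ of such manifolds defines an integral VHS of K3-type, see \cite[Section 2]{Phi}. By the local Torelli theorem, $df$ and the Kodaira-Spencer map have the same kernel, so $\rk f=\Var(\pi)$. The bundle $\pi_*K_{\mathcal X/B}$ is a positive power of $\LL$, and its $L^2$ metric is a constant multiple of the one induced by $h$.

\subsection{Pluriharmonic metrics}

Let $E$ be a finite-dimensional real representation of $\Gamma$. A metric on $E$ is an equivariant smooth family $(H_b)_{b\in\tB}$ of scalar products on $E$. We denote its hermitian extension by $\langle\cdot,\cdot\rangle$ and the associated norm by $|\cdot|$. In local holomorphic coordinates, viewing $H$ as a matrix, set $\theta_j:=-\frac12H^{-1}\partial_jH$. The adjoint of $\theta_j$ is its complex conjugate $\overline\theta_j$. The metric is \emph{pluriharmonic} if
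\begin{equation}\label{eq pluri}
\dbar_j\theta_i=[\overline\theta_j,\theta_i],\qquad[\theta_i,\theta_j]=0\qquad\text{for all }i,j.
\end{equation}
In this case $\dbar-\overline\theta$ is an integrable holomorphic structure on the flat bundle associated to $E_\C$. Moreover, $H$ solves an analytic elliptic system in holomorphic coordinates, so it is real-analytic.

\begin{thm}[Corlette \cite{Cor}, Siu \cite{Siu}, Sampson \cite{Sam}]\label{thm Corlette}
If $B$ is compact Kähler and $E$ is semisimple, then $E$ has a pluriharmonic metric $H$. If $\Gamma$ preserves a non-degenerate symmetric form $q$ on $E$, one can take $H=q(S\,\cdot,\cdot)$ with $S^2=1$.
\end{thm}

The second assertion is the existence of an equivariant harmonic map to the symmetric space of $\mathrm O(q)$.

Along a disk, \eqref{eq pluri} gives $H_{z\bar z}=2H(\theta\overline\theta+\overline\theta\theta)$. Hence every holomorphic function $x(z)$ with values in $E_\C$ satisfies
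\begin{equation}\label{eq norm}
\partial_z|x|^2=\langle x'-2\theta x,x\rangle,\qquad
\partial_z\partial_{\bar z}|x|^2=2|x'-\theta x|^2+2|\overline\theta x|^2-|x'|^2 .
\end{equation}
If $x$ is constant and real, the second expression equals $4|\theta x|^2$. By the Cauchy-Schwarz inequality, $\log|x|$ is then plurisubharmonic.

\section{Comparison of the two metrics}\label{section comparison}

Throughout Sections \ref{section comparison} and \ref{section max}, we work with a VHS of K3-type under the following assumptions.
\begin{itemize}
\item[(A)] The base $B$ is a smooth projective surface, $\rk f=2$ and $T=V$. There is an equivariant smooth map $e:\tB\to V$ with $e\in P^\perp$ and $q(e)>0$ at every point.
\end{itemize}
The last condition always holds after an étale cover of degree at most two, since the positive vectors of $P^\perp$ form two convex cones. We will eventually show that (A) is contradictory.

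\subsection{The comparison function}

We define an equivariant real-analytic family of $q$-symmetric endomorphisms $S$ of $V$, with $S^2=\eps\in\{0,1\}$, as follows.
\begin{itemize}
\item If $V$ has no non-zero invariant isotropic subspace, then every invariant subspace is non-degenerate, so $V$ is semisimple. We take $S$ as in Theorem \ref{thm Corlette}, and $\eps=1$.
\item Otherwise, let $I$ be a minimal non-zero invariant isotropic subspace. The representation $V/I^\perp\simeq I^*$ is irreducible. We pull back a pluriharmonic metric on it to a semi-positive form $H=q(S\,\cdot,\cdot)$ on $V$. Then $S$ has kernel $I^\perp$ and image $I$, so $\eps=0$. We lift $\theta$ to $V_\C$ using a fixed linear complement of $I^\perp$.
\end{itemize}
In both cases $\langle x,y\rangle=h(Sx,y)$ and $\partial_zS=-2S\theta$, and \eqref{eq norm} holds for functions with values in $V_\C$. We also fix a constant hermitian norm $\|\cdot\|$ on $V_\C$. Locally on $\tB$, one has $\|Sx\|\leqslant C|x|$. Here and below, $C$ denotes a positive constant which may change from line to line.

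\begin{df}
The \emph{comparison function} is $\lambda:=|\sigma|^2/h(\sigma)$.
\end{df}

It is a real-analytic function on $B$. One has $\lambda\geqslant\eps$, with equality exactly where $S\sigma=\eps\sigma$. At a point of $\tB$ where $\lambda>\eps$, we introduce the hermitian form and the vector
\[k(x,y):=h((\lambda+S)x,y),\qquad n:=(\lambda-S)\overline\sigma,\]
as well as the subspaces
\begin{gather*}
W:=\{x\in V_\C\mid q(x,\sigma)=k(x,\sigma)=0\},\qquad \ell:=\C\sigma+\C n,\\
U:=P+SP,\qquad R:=U\cap P^\perp,\qquad N:=U^\perp.
\end{gather*}
The subspaces $U$ and $N$ are $S$-stable, and $U_\C=\ell+\overline\ell$.

\begin{lem}\label{lem linear}
At a point where $\lambda>\eps$, the following holds.
\begin{enumerate}
\item One has $\sigma^\perp=\C\sigma\oplus W$. The form $k|_W$ has kernel $\C n$ and exactly one positive eigenvalue.
\item The space $\ell$ is a plane on which $h$ has signature $(1,1)$.
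\item The space $R$ is non-zero and negative definite, so that $V=P\oplus R\oplus N$. The form $k|_{N_\C}$ is non-degenerate with exactly one positive eigenvalue. One has a $k$-orthogonal sum $W=(W\cap U_\C)\oplus N_\C$, and $k<0$ on $(W\cap U_\C)\setminus\C n$.
\item There is $w\in N$ such that $q(w)>0$ and $k<0$ on $(W\cap w^\perp)\setminus\C n$.
\item If $\nu\in N_\C$ is non-zero and $k(\nu)\geqslant0$, then $k(\nu,e)\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $t\geqslant\lambda$ the operator $t+S$ is invertible, because $(t+S)(t-S)=t^2-\eps$. Letting $t\to\infty$, we see that $k$ and $h$ have the same signature on every non-degenerate $S$-stable subspace. Moreover,
\[k(\sigma)=2\lambda h(\sigma),\quad k(x,n)=(\lambda^2-\eps)q(x,\sigma),\quad q(n,\sigma)=0,\quad h(n)=(\eps-\lambda^2)h(\sigma).\]
Thus, for the form $k$ of signature $(3,p)$, the vector $\sigma$ is positive, the vector $n\neq 0$ is isotropic and orthogonal to $\sigma$, and $W$ is the orthogonal of $\ell$. This gives (1) and (2).

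The elements of $R$ are the vectors $Sx-y$, where $x\in P$ and $y$ is the orthogonal projection of $Sx$ to $P$. One has $q(Sx-y)=\eps q(x)-q(y)$, and
\[q(x)q(y)\geqslant q(x,y)^2=|x|^4\geqslant\eps q(x)^2.\]
The last inequality is strict unless $Sx=\eps x$, in which case $Sx-y=0$. So $R$ is negative definite. If $R=0$, then $S|_P$ is symmetric and non-negative with square $\eps$, which forces $\lambda=\eps$. It follows that $N$ is non-degenerate with one positive direction. The rest of (3) now follows from (1).

For (4), take $w_0\in N$ with $q(w_0)>0$ and set $w:=(\lambda+S)w_0$. Then $k(w_0)>0$, $q(\cdot,w)=k(\cdot,w_0)$ and $q(w)=(\lambda^2+\eps)q(w_0)+2\lambda|w_0|^2>0$. We conclude by (1).

For (5), write $e=e_R+e_N$. Then $q(e_N)\geqslant q(e)>0$, so $k(e_N)>0$. By (3), we get $k(\nu,e)=k(\nu,e_N)\neq0$.
\end{proof}

\subsection{The Levi form}

Consider a holomorphic disk in $\{\lambda>\eps\}\subset\tB$. Since $q(\sigma',\sigma)=0$, we can write
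\[\sigma'=\gamma\sigma+A\quad\text{with }A\in W,\qquad a:=A-\theta\sigma,\qquad c:=\overline\theta\sigma.\]
Then
\begin{equation}\label{eq dS}
\partial_z(S\sigma)=\gamma S\sigma+2Sa-SA,\qquad\partial_{\bar z}(S\sigma)=-2Sc.
\end{equation}
If $\lambda$ is constant on the disk, it follows that
\begin{equation}\label{eq dn}
\partial_z\overline n=\gamma\overline n+(\lambda+S)A-2Sa,\qquad\partial_{\bar z}\overline n=2Sc.
\end{equation}

\begin{prop}\label{prop Levi}
One has $h(\sigma)\,\lambda_{z\bar z}\geqslant2|a|^2+|c|^2-k(A)$.
\end{prop}

\begin{proof}
Multiplying $\sigma$ by a holomorphic unit, we may assume that $h(\sigma)=1$ and $\gamma=0$ at the point considered. We differentiate $|\sigma|^2=\lambda h(\sigma)$ using \eqref{eq norm} and $k(A,\sigma)=0$. This gives $\lambda_z=2\langle a,\sigma\rangle$ and
\[\lambda_{z\bar z}=2|a|^2+2|c|^2-k(A)-2\,\mathrm{Re}\big(\overline{\lambda_z}\,h(A,\sigma)\big).\]
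Now $-\lambda h(A,\sigma)=\langle A,\sigma\rangle=\frac12\lambda_z+\langle\sigma,c\rangle$. Since $|\sigma|^2=\lambda$, we obtain
\[-2\,\mathrm{Re}\big(\overline{\lambda_z}\,h(A,\sigma)\big)=\frac{|\lambda_z+\langle\sigma,c\rangle|^2-|\langle\sigma,c\rangle|^2}{\lambda}\geqslant-|c|^2.\qedhere\]
\end{proof}

The vector $A$ depends linearly on the tangent vector of the disk. By Lemma \ref{lem linear}(1), the form $i\ddbar\lambda$ is therefore nowhere negative definite on $\{\lambda>\eps\}$.

\subsection{A strong maximum principle}

Assume that $\lambda_0:=\max_B\lambda>\eps$. Let $M:=\{\lambda=\lambda_0\}\subset B$, and let $\tM$ be its preimage in $\tB$. Fix $b_0\in\tM$. We use the subscript $0$ for the objects attached to $b_0$, and we denote by $x_N$ the orthogonal projection of $x\in V_\C$ to the constant subspace $(N_0)_\C$.

\begin{prop}\label{prop max}
Let $(\C,0)\to(\tB,b_0)$ be a holomorphic germ. Suppose that, along this germ, either $\sigma_N\equiv0$, or $\sigma_N=z^j\nu+O(z^{j+1})$ with $k_0(\nu)<0$. Then the germ is contained in $\tM$, and $\ell$ is constant along it.
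\end{prop}

\begin{proof}
Set $\zeta:=(\sigma_N,(S\sigma)_N)$. This is a real-analytic function of $z$ vanishing at $0$. The $N_0$-components of $\sigma$, $S\sigma$, $n$ and $Sn$ are all $O(\|\zeta\|)$. Let $W_1$ be the orthogonal complement of $n$ in $W$ for $\|\cdot\|$, and write $A=mn+A_1$ with $A_1\in W_1$. The functions $m$ and $\gamma$ are bounded, and $k(A)=k(A_1)$. Put $G:=|a|^2+|c|^2+\|A_1\|^2$. From $\sigma'=\gamma\sigma+mn+A_1$ and \eqref{eq dS}, we get
\begin{equation}\label{eq zeta}
\|\sigma_N'\|\leqslant C(\|A_1\|+\|\zeta\|),\qquad\|d\zeta\|^2\leqslant C(G+\|\zeta\|^2).
\end{equation}

By Lemma \ref{lem linear}(3), there is $w_0\in(N_0)_\C$ with $k_0(w_0)>0$ and, in the second case, $k_0(\nu,w_0)=0$. In both cases $|k_0(\sigma_N',w_0)|\leqslant C|z|\,\|\sigma_N'\|$, whence
\[|k_0(A_1,w_0)|\leqslant C\big(|z|\,\|A_1\|+\|\zeta\|\big).\]
At $z=0$, the form $-k$ is positive definite on the kernel of $k_0(\cdot,w_0)$ in $W_1$. So for large $C$, the form $-k+C|k_0(\cdot,w_0)|^2$ is positive definite on $W_1$, uniformly for small $z$. It follows that $-k(A_1)\geqslant C^{-1}\|A_1\|^2-C\|\zeta\|^2$ near $0$. Proposition \ref{prop Levi} now gives
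\begin{equation}\label{eq strong}
\lambda_{z\bar z}\geqslant C^{-1}G-C\|\zeta\|^2 .
\end{equation}
By \eqref{eq zeta}, we also have $\lambda_{z\bar z}\geqslant C^{-1}\|d\zeta\|^2-C\|\zeta\|^2$.

Suppose that $\zeta\not\equiv0$, and let $s\geqslant1$ be its order of vanishing at $0$. On a circle of small radius $r$, the mean of $\|d\zeta\|^2$ is at least $C^{-1}r^{2s-2}$, while $\|\zeta\|^2\leqslant Cr^{2s}$. So $\lambda_{z\bar z}$ has positive mean on all small circles. By Jensen's formula, the means of $\lambda$ on these circles exceed $\lambda_0$, which is absurd.

Hence $\zeta\equiv0$. By \eqref{eq strong}, $\lambda$ is subharmonic, hence constant, and $G\equiv0$. Thus $A=mn$ and $Sa=Sc=0$. As $(\lambda+S)n\in\C\overline\sigma$, formula \eqref{eq dn} shows that the derivatives of $n$ lie in $\ell$. So do those of $\sigma$, and $\ell$ is constant.
\end{proof}

Take $w$ as in Lemma \ref{lem linear}(4) at $b_0$. Since $T=V$, the equation $q(\sigma,w)=0$ defines a curve through $b_0$. Each of its branches satisfies the assumption of Proposition \ref{prop max}. We thus have inclusions of germs at $b_0$,
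\begin{equation}\label{eq germs}
\{\sigma\in\ell_0\}\subset\{\sigma_N=0\}\subset\{q(\sigma,w)=0\}\subset\{b\in\tM\mid\ell(b)=\ell_0\}\subset\{\sigma\in\ell_0\},
\end{equation}
which are therefore equalities.

\begin{df}
The \emph{leaf} through $b_0\in\tM$ is the connected component of $f^{-1}(\PP(\ell_0))$ containing $b_0$.
\end{df}

\begin{cor}\label{cor leaves}
The leaves are closed analytic curves in $\tB$ which form a partition of $\tM$. They have the following properties.
\begin{enumerate}
\item The spaces $\ell$, $U$ and $N$ are constant along each leaf. The restriction of $\omega$ to a leaf is non-negative, and it is generically positive on each irreducible component on which $f$ is non-constant.
\item Along a germ at $b_0\in\tM$ which is not contained in the leaf, one has $\sigma_N=z^j\nu+O(z^{j+1})$ with $\nu\neq0$ and $k_0(\nu)\geqslant0$.
\item If $f$ is an immersion at $b_0$, the leaf is smooth at $b_0$, and $j=1$ for every germ transverse to it.
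\end{enumerate}
\end{cor}

\begin{proof}
By \eqref{eq germs}, the set $\{b\in\tM\mid\ell(b)=\ell_0\}$ is open and closed in $f^{-1}(\PP(\ell_0))$, and it has pure dimension one. This proves the first statement. Since $\sigma\perp w$ on the whole leaf, (1) follows from \eqref{eq curvature}. Assertion (2) is a reformulation of Proposition \ref{prop max}.

In the situation of (3), the map $f$ identifies the germ of the leaf with a germ of the line $\PP(\ell_0)$. If $\sigma'_N(0)=0$, then $A\in W\cap U_\C$ at $z=0$. Proposition \ref{prop Levi} gives $k(A)\geqslant0$ there, so $A\in\C n$ by Lemma \ref{lem linear}(3). The germ is then tangent to the leaf.
\end{proof}

\section{The maximum set}\label{section max}

This section is devoted to the proof of the following statement.

\begin{thm}\label{thm equality}
Under assumption \emph{(A)}, one has $\lambda\equiv\eps$.
\end{thm}

Suppose that $\lambda_0>\eps$. The set $M$ is compact and real-analytic, and by Corollary \ref{cor leaves} its real dimension $d$ is $2$, $3$ or $4$. Recall that its $d$-dimensional Hausdorff measure is finite, and that it is an analytic submanifold of dimension $d$ outside a countable union of submanifolds of smaller dimension \cite[3.4.8]{Fed}. We exclude the three values of $d$ in turn.

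\subsection{Dimension two}

By Lelong's inequality, the leaves which meet a small ball have area bounded below in the ball of twice the radius. As they are disjoint, they form a locally finite family. So $M$ is a compact complex curve, and the leaves are the connected components of $\tM$.

Let $Y$ be a connected component of $M$, and let $F$ be a leaf above it. The stabilizer of $F$ in $\Gamma$ preserves the subspaces $U$ and $N$ attached to $F$. They define flat subbundles on a neighborhood of $Y$ which retracts onto $Y$. Let $\Omega$ be a relatively compact open neighborhood of $Y$ inside it. By \eqref{eq germs}, we may choose $\Omega$ so that $\eps<\lambda<\lambda_0$ and $\sigma_N\neq0$ on $\overline\Omega\setminus Y$.

Let $\psi:\overline\Omega\to[-\infty,\infty)$ be continuous, finite on a dense set, and equal to $-\infty$ on $Y$. For small $\delta>0$, the function $\lambda+\delta\psi$ attains its maximum at a point $b_1\in\Omega\setminus Y$, and this maximum exceeds all its values on $\partial\Omega$. We choose $\psi$ so as to contradict this.

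\medskip
\noindent\emph{Case 1: $f$ is non-constant on $F$.} After blowing up points of $Y$, the zero scheme of $\sigma_N$ is a divisor $Z=\sum m_iY_i$, with all $m_i>0$, supported on the total transform of $Y$. Then $\sigma_N$ embeds $\LL(Z)$ as a line subbundle of the flat bundle $N_\C$. At a point of $Z$, take a germ not contained in $Z$ and project it to $B$. By Corollary \ref{cor leaves}(2), the fiber of $\LL(Z)$ at this point is spanned by a vector $\nu$ with $k(\nu)\geqslant0$. By Lemma \ref{lem linear}(5), the linear form $k(\cdot,e)$ is a continuous trivialization of $\LL(Z)$ over the support of $Z$. Using Corollary \ref{cor leaves}(1), we get
\[Z\cdot Y_i=-\LL\cdot Y_i\leqslant0\quad\text{for all }i,\]
with at least one strict inequality. As $Z$ is connected, the matrix $(Y_i\cdot Y_j)$ is negative definite.

By Grauert's criterion \cite{Gra}, $Z$ can be contracted to a point. After shrinking $\Omega$, there is thus a holomorphic map $g$ to some $\C^r$ which vanishes exactly on $Y$ and is an immersion elsewhere. The function $\psi:=\log\|g\|^2+\|g\|^2$ is strictly plurisubharmonic outside $Y$. Hence $i\ddbar\lambda$ is negative definite at $b_1$, contrary to Proposition \ref{prop Levi}.

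\medskip
\noindent\emph{Case 2: $f$ is constant on $F$.} The non-zero negative definite space $R$ is now also constant along $F$, and it defines a flat subbundle near $\overline\Omega$. The projection $\sigma_R$ vanishes on $Y$. It does not vanish identically, because $T=V$. Set
\[\psi:=\log(-h(\sigma_R))-\log h(\sigma),\qquad\text{so that}\qquad i\ddbar\psi\geqslant\omega.\]
Call an irreducible curve of $B$ \emph{contracted} if $f$ is locally constant along it. Such curves lie in the critical locus of $f$, so they are finite in number. We choose $\Omega$ so small that every contracted curve contained in $\Omega$ is contained in $Y$.

Take $w$ as in Lemma \ref{lem linear}(4) at a lift of $b_1$, and parametrize a branch of $\{q(\sigma,w)=0\}$ through this point. Along the branch, $A\in W\cap w^\perp$. By continuity, $k(A)\leqslant o(1)\|A\|^2$ as $z\to0$. On the other hand, $W$ is transverse to $\sigma$, so \eqref{eq curvature} gives $\omega\geqslant C^{-1}\|A\|^2\,i\,dz\wedge d\overline z$. By Proposition \ref{prop Levi},
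\[(\lambda+\delta\psi)_{z\bar z}\geqslant C^{-1}\delta\|A\|^2\quad\text{near }z=0.\]
The maximum principle gives $A\equiv0$, so $b_1$ lies on a contracted curve $Y'$. On $Y'\cap\Omega$ one has $A=0$, so $\lambda+\delta\psi$ is subharmonic there. It is therefore constant on the component of $Y'\cap\Omega$ through $b_1$. As $Y'\not\subset\Omega$, this component accumulates on $\partial\Omega$, a contradiction.

\subsection{Dimension three}

In this case we construct an invariant measure on the space of leaves, and then show that the average of $\omega$ over the leaves is not positive. The averaging is a version of the foliation cycles of Ruelle and Sullivan \cite{RS}. We set it up directly, since $M$ may be singular.

Let $\Pi(b)\in\End(V_\C)$ be the $h$-orthogonal projection onto $\ell(b)$. By Lemma \ref{lem linear}(2), the map $\Pi$ is real-analytic near $\tM$. It is equivariant for the action of $\Gamma$ by conjugation. Its non-empty fibers
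\[F_t:=\{b\in\tM\mid\Pi(b)=t\}\]
are closed analytic curves and unions of leaves, by the proof of Corollary \ref{cor leaves}.

Let $\tM^\circ$ be the set of points where $\tM$ is an analytic three-manifold, $f$ is an immersion and $d(\Pi|_{\tM})\neq0$. Its complement in $\tM$ is a countable union of submanifolds of dimension at most two. This complement therefore meets $F_t$ in a set of area zero for all but countably many $t$. On $\tM^\circ$ the map $\Pi$ has rank one, so $\mathcal T:=\Pi(\tM^\circ)$ is a non-empty countable union of embedded analytic arcs. Two such arcs have the same tangent at all but countably many of their common points. After removing a countable $\Gamma$-invariant subset from $\mathcal T$, we may thus assume the following for every $t\in\mathcal T$:
\begin{itemize}
\item the set $F_t\setminus\tM^\circ$ has area zero;
\item there is a unit vector $\mu_t\in\End(V_\C)$, unique up to sign, such that $d\Pi(T_b\tM)=\R\mu_t$ for all $b\in F_t\cap\tM^\circ$.
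\end{itemize}

Let $dt$ be the length measure on $\mathcal T$, and let $\kappa$ be a Kähler form on $B$. For every compact set $K\subset\tB$, Eilenberg's inequality \cite[2.10.25]{Fed} bounds $\int_{\mathcal T}\int_{F_t\cap K}\kappa\,dt$ by a multiple of the three-dimensional measure of $\tM\cap K$. This integral is therefore finite.

By a \emph{density} we mean a measurable family $\Xi=(\Xi_t)$ of real differential forms on the normalizations of the curves $F_t$, such that $\Xi_t\otimes dt$ is $\Gamma$-invariant and $\Xi_t$ is bounded with respect to $\kappa$ over compact subsets of $\tB$, uniformly in $t$. The invariance holds whenever $\Xi_t$ is given by a $\Gamma$-invariant expression which is even and homogeneous of degree one in $\mu_t$. Fix a compactly supported smooth function $\chi\geqslant0$ on $\tB$ with $\sum_{g\in\Gamma}g^*\chi=1$. For a density of two-forms, set
\[J(\Xi):=\int_{\mathcal T}\int_{F_t}\chi\,\Xi_t\,dt.\]
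By invariance, if $\Xi\geqslant0$ and $J(\Xi)=0$, then $\Xi$ vanishes almost everywhere.

\begin{lem}\label{lem Stokes}
Let $\Phi$, $\Theta$ and $\Xi$ be densities of forms of degrees $0$, $1$ and $2$. If $i\ddbar\Phi_t\geqslant\Xi_t+d\Theta_t$ in the sense of currents for almost every $t$, then $J(\Xi)\leqslant0$.
\end{lem}

\begin{proof}
Integrating by parts on each curve gives
\[J(\Xi)\leqslant\int_{\mathcal T}\int_{F_t}(\Phi_t\,i\ddbar\chi+d\chi\wedge\Theta_t)\,dt.\]
Multiply the integrand by $1=\sum_gg^*\chi$ and translate the term of index $g$ by $g$. Only finitely many terms are non-zero. We obtain the integral of $\chi$ times the same expression, in which $\chi$ is replaced by $\sum_g(g^{-1})^*\chi=1$. This is zero.
\end{proof}

\noindent\emph{Step 1: an invariant measure on the space of leaves.} Let $E'\subset\End(V_\C)$ be the smallest real subspace containing $\mu_t$ for almost every $t$. It is non-zero and $\Gamma$-invariant. Choose an irreducible quotient $E$ of $E'$ and a pluriharmonic metric on $E$. Let $\Psi_t$ be the norm of the image of $\mu_t$ in $E$, viewed as a function on $F_t$. By minimality of $E'$, the density $\Psi$ is positive for $t$ in a set of positive measure, and it vanishes for the other $t$. As noted after \eqref{eq norm}, $\log\Psi_t$ is subharmonic, so
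\[i\ddbar\Psi_t\geqslant\Psi_t\,i\,\partial\log\Psi_t\wedge\dbar\log\Psi_t\]
whenever $\Psi_t>0$. By Lemma \ref{lem Stokes}, $\Psi_t$ is locally constant on $F_t$ for almost every $t$.

\medskip
\noindent\emph{Step 2: the transverse derivative of the period.} Let $t\in\mathcal T$. The map $f$ is non-constant on $F_t$, so the line $\PP(\ell)$ attached to $F_t$ lies in the quadric $\{q=0\}$. Hence $\ell$ and $\overline\ell$ are $h$-orthogonal, and the projection onto $N_\C$ is $1-t-\overline t$. Set
\[\nu_t:=(1-t-\overline t)\,\mu_t\,\sigma .\]
This vector depends holomorphically on the point of $F_t$. At $b\in F_t\cap\tM^\circ$, choose $X\in T_b\tM$ with $d\Pi(X)=\mu_t$. Differentiating $\sigma=\Pi\sigma$ gives $\nu_t=(d\sigma(X))_N$. By Corollary \ref{cor leaves}, $\nu_t\neq0$ and $k(\nu_t)\geqslant0$ at $b$.

Near any point of the normalization of $F_t$, we can therefore write $\nu_t=z^j\nu$, where $j\geqslant0$ and $\nu$ is holomorphic and nowhere zero. By continuity, $k(\nu)\geqslant0$. Let $\varphi:=k(\cdot,e)$, a smooth family of linear forms on $V_\C$ defined near $\tM$. The conditions $\nu\perp\ell+\overline\ell$ and $k(\nu)\geqslant0$ are closed in $\tM\times V_\C$. So Lemma \ref{lem linear}(5) gives $|\varphi(\nu)|\geqslant C^{-1}\|\nu\|$ over compact subsets of $\tB$, uniformly in $t$. The form
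\[\beta_t:=\frac{(\dbar\varphi)(\nu)}{\varphi(\nu)}\]
is thus smooth, and uniformly bounded over compact sets. It depends only on the line $\C\nu$. Put
\[\xi_t:=i(\beta_t-\overline\beta_t),\qquad u_t:=\log\frac{|\varphi(\nu_t)|^2}{h(\sigma)}.\]
Since $\beta_t=\dbar\log\varphi(\nu)$, we have $i\ddbar u_t=\omega+d\xi_t$ outside the zeros of $\nu_t$.

\medskip
\noindent\emph{Step 3: conclusion.} For $0<\delta<\frac12$, the functions $\Phi_t:=\Psi_t^{1-2\delta}e^{\delta u_t}$ form a density. Omitting the index $t$, for almost every $t$ we have, outside the zeros of $\nu_t$,
\begin{align*}
i\ddbar\Phi&=\delta\,\Phi\,\omega+\delta\,d(\Phi\xi)+\delta^2\Phi\,(i\,\partial u\wedge\dbar u-du\wedge\xi)\\
&\geqslant\delta\,\Phi\,\omega+\delta\,d(\Phi\xi)-C\delta^2\Phi\,\kappa .
\end{align*}
The inequality is obtained by completing the square. The constant $C$ depends only on the bound for $\xi$, which is uniform on $\tM$ by invariance and compactness of $M$. Near a zero of $\nu_t$, the function $\Phi$ is $|z|^{2j\delta}$ times a smooth function, so its distributional derivatives of order at most two are integrable. The inequality thus holds everywhere in the sense of currents.

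Lemma \ref{lem Stokes} gives $J(\Phi\omega)\leqslant C\delta J(\Phi\kappa)$. Letting $\delta\to0$, dominated convergence yields $J(\Psi\omega)\leqslant0$. But $\omega>0$ almost everywhere on each $F_t$ by Corollary \ref{cor leaves}(1), and $\Psi$ is not almost everywhere zero. This is a contradiction.

\subsection{Dimension four}

Here $\lambda$ is constant. We work on a small open subset of $\tB$ which $f$ maps isomorphically onto a surface $\Sigma\subset\PP(V_\C)$. For every point $b$ of this set, $\Sigma$ contains the germ at $f(b)$ of the line $\PP(\ell(b))$.

The surface $\Sigma$ is not a piece of a plane. Otherwise $f$ would take its values in $\PP(Q)$ for an isotropic subspace $Q\subset V_\C$. Since $T=V$, we would have $Q+\overline Q=V_\C$, hence $Q\cap\overline Q\subset V_\C^\perp=0$. The sum $Q\oplus\overline Q$ is $h$-orthogonal, so the number of positive eigenvalues of $h$ would be even, whereas it is three.

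The projective second fundamental form of $\Sigma$ is therefore non-zero, and it vanishes on the direction of $\PP(\ell(b))$. On a smaller open set, this direction is a continuous choice among at most two disjoint holomorphic fields of directions. So $\ell$ is a holomorphic subbundle there, and $\partial_z\overline n\in\overline\ell\subset U_\C$ along every disk.

Fix a point of this open set and a disk through it. Projecting \eqref{eq dn} to $N_\C$ at that point gives $(\lambda+S)A_N=2Sa_N$. Hence
\[k(A_N)=\frac{4\,h(Sa_N,(\lambda-S)Sa_N)}{\lambda^2-\eps}=\frac{4\eps\,(\lambda h(a_N)-|a_N|^2)}{\lambda^2-\eps}\leqslant\frac{4\eps}{\lambda+1}|a_N|^2,\]
where we used that $h(x)\leqslant|x|^2$ if $\eps=1$. On the other hand, Proposition \ref{prop Levi} and Lemma \ref{lem linear}(3) give
\[2|a_N|^2\leqslant2|a|^2\leqslant k(A)\leqslant k(A_N).\]
As $4\eps/(\lambda+1)<2$, we get $|a_N|=0$. Then $A_N=0$ and $k(A)=0$, so $A\in\C n$. This holds for every tangent direction, which contradicts $\rk f=2$. The proof of Theorem \ref{thm equality} is complete. \qed

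\section{Existence of a polarization}\label{section polarization}

\subsection{Real variations}

\begin{thm}\label{thm real}
Let $(\rho,f)$ be a VHS of K3-type on a connected projective manifold $B$, with $\rk f\geqslant2$. Then $T^\perp$ contains a non-zero vector $\alpha$ with $q(\alpha)\geqslant0$.
\end{thm}

\begin{proof}
Suppose that $T^\perp$ is zero or negative definite. Then $T$ is non-degenerate with three positive directions, and we may replace $V$ by $T$.

If $\dim B>2$, choose finitely many points of $\tB$, with distinct images in $B$, whose planes $P$ span $V$ and at which $df$ has rank at least two. By Bertini's theorem, their images lie on a smooth complete intersection surface of large degree, whose tangent plane at one of them is mapped injectively by $df$. By the Lefschetz theorem, the preimage of this surface in $\tB$ is connected. The restricted VHS has rank two and span $V$. After an étale cover, we may therefore assume (A).

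By Theorem \ref{thm equality}, $S\sigma=\eps\sigma$. If $\eps=0$, then $T\subset I^\perp$, which is excluded. So $\eps=1$. Let $V^\pm$ be the eigenbundles of $S$, and denote the corresponding projections by $x\mapsto x_\pm$. Then $V^+=P\oplus\R w$, where $w\perp P$ is normalized by $q(w)=1$ and $q(w,e)>0$. The map $w$ is real-analytic and equivariant.

Differentiating $S^2=1$ shows that each $\theta_i$ exchanges $V^+_\C$ and $V^-_\C$ and is skew-symmetric for $q$. A section $x$ of $V^+_\C$ satisfies $(\partial_jx)_-=\theta_jx$ and $(\dbar_jx)_-=\overline\theta_jx$. By \eqref{eq pluri},
\begin{equation}\label{eq rule}
\dbar_j(\theta_ix)=\overline\theta_j\theta_ix+\theta_i(\dbar_jx)_+ .
\end{equation}
Applying $\dbar_j$ to $S\sigma=\sigma$ gives $\overline\theta_j\sigma=0$, that is, $\theta_j\overline\sigma=0$.

\medskip
\noindent\emph{Step 1: the Hodge bundle is big.} Set $\phi_j:=q(\partial_j\sigma,w)$. Differentiating the scalar products of $\sigma$, $\overline\sigma$ and $w$ gives
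\[(\dbar_j\overline\sigma)_+\equiv\overline\phi_j\,w\mod\overline\sigma,\qquad(\dbar_jw)_+=-\overline\phi_j\,\sigma/h(\sigma).\]
Suppose that some $\phi_j$ is not identically zero. By analyticity, \eqref{eq rule} with $x=\overline\sigma$ gives $\theta_iw=0$ for all $i$. Then \eqref{eq rule} with $x=w$ gives $\theta_i\sigma=0$. So $\theta_i$ vanishes on $V^+_\C$, and $\theta_i=0$ by skew-symmetry. Thus $V^+$ is constant and $f$ takes its values in a conic, contrary to $\rk f=2$.

Hence $\phi_1=\phi_2=0$. By \eqref{eq curvature}, $\omega$ is semi-positive, and it is positive where $f$ is an immersion. So $\LL$ is nef and big.

\medskip
\noindent\emph{Step 2: the derivative of $w$.} We now have $\eta_i:=\partial_iw=\theta_iw$. Formula \eqref{eq rule} and its conjugate give
\begin{equation}\label{eq w}
\partial_i\dbar_jw=\overline\theta_j\eta_i=\theta_i\overline\eta_j .
\end{equation}
This vector lies in $V^+_\C$. By skew-symmetry it is orthogonal to $\sigma$ and $\overline\sigma$, so it is a multiple of $w$. Formula \eqref{eq w} also says that $\eta:=\partial w$ is holomorphic for the structure $\dbar-\overline\theta$.

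For $x\in V^-_\C$, the vector $\theta_ix\in V^+_\C$ is orthogonal to $\overline\sigma$, so $\theta_ix\equiv-q(x,\eta_i)w$ modulo $\overline\sigma$. Thus $\theta_j\theta_ix=-q(x,\eta_i)\eta_j$. Since $[\theta_1,\theta_2]=0$, the vectors $\eta_1$ and $\eta_2$ are linearly dependent. In other words, $\eta$ has rank at most one.

\medskip
\noindent\emph{Step 3: a symmetric differential.} Since $T=V$, the real vector $w(b)$ is not orthogonal to all derivatives of $\sigma$ at $b$. Let $m\geqslant1$ be the smallest integer such that $\tau_K:=q(w,\partial^K\sigma)$ is not identically zero for some multi-index $K$ of length $m$. By minimality, the $\tau_K$ with $|K|=m$ define a section $\tau$ of $\mathrm{Sym}^m\Omega^1_B\otimes\LL^{-1}$.

Write $\partial^K=\partial_i\partial^{K'}$. Differentiating $q(w,\partial^{K'}\sigma)=0$ gives
\[\tau_K=-q(\eta_i,\partial^{K'}\sigma),\qquad q(\dbar_jw,\partial^{K'}\sigma)=0.\]
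Applying $\partial_i$ to the second identity and using Step 2, we get
\[\dbar_j\tau_K=q(\dbar_jw,\partial_i\partial^{K'}\sigma)=-q(\partial_i\dbar_jw,\partial^{K'}\sigma)=0.\]
So $\tau$ is holomorphic. By the first identity, $\eta\not\equiv0$, and $\tau$ vanishes whenever one of its arguments lies in $\ker\eta$.

Let $\mathcal C\subset\Omega^1_B$ be the saturation of the image of the transpose of $\eta$. It is a line bundle, and a subbundle outside finitely many points. Then $\tau$ is a non-zero section of $\mathcal C^m\otimes\LL^{-1}$, so $\mathcal C$ is big. This contradicts Bogomolov's theorem \cite{Bog}, by which an invertible subsheaf of $\Omega^1_B$ has Iitaka dimension at most one.
\end{proof}

We keep the assumptions of Theorem \ref{thm real}. The space $T_0:=T\cap T^\perp$ is an isotropic subspace of $P^\perp$, so $\dim T_0\leqslant1$. The quotient $T/T_0$ has signature $(2,m)$ for some $m$. This follows from the theorem if $T_0=0$, and from the inclusion $T/T_0\subset T_0^\perp/T_0$ otherwise. Thus $f$ induces a map
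\[f_0:\tB\longrightarrow\mathcal D\]
to the bounded symmetric domain of $T/T_0$, and $\omega$ is the pullback of a positive multiple of the Bergman metric. If $T_0=0$, then $f_0=f$. If $T_0=\R v$, then $f$ maps each fiber of $f_0$ into an affine line $\{[\sigma_0+tv]\mid t\in\C\}$. In both cases $f_0$ is non-constant, so $\omega\geqslant0$ and $\omega\not\equiv0$. By comparing degrees, we find that
\begin{equation}\label{eq flat}
\text{there is no non-zero morphism from $\LL$ to a flat line bundle.}
\end{equation}

\subsection{Integral variations}

\begin{prop}\label{prop field}
In the situation of Theorem \ref{thm real}, suppose that the VHS is integral.
\begin{enumerate}
\item If $T_0=0$, then $T$ is defined over a real number field of degree at most $\dim V/\dim T$.
\item If $T_0\neq0$, then $T_0$ is spanned by an integral vector $v$, which is $\Gamma$-invariant up to sign.
\end{enumerate}
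\end{prop}

\begin{proof}
(1) The space $T$ underlies a polarized real VHS, of signature $(2,m)$ with $m\geqslant2$. We claim that every $q$-symmetric $\Gamma$-equivariant endomorphism $u$ of $T_\C$ is a scalar. By the theorem of the fixed part (\cite[Section 7]{Gri}, \cite[1.11]{Del}), the Hodge components of $u$ are flat. They are also symmetric, so we may assume that $u$ has pure type.

Suppose that $u\neq0$ has type $(-1,1)$ or $(-2,2)$. Its image is a constant subspace of dimension at most two. It contains $\overline\sigma$ at every point; for type $(-1,1)$, this is because the maps $H^{2,0}\to H^{1,1}$ and $H^{1,1}\to H^{0,2}$ induced by $u$ are adjoint. This contradicts $\rk f\geqslant2$. The opposite types are excluded by conjugation. If $u$ has type $(0,0)$, then $\sigma$ and $\overline\sigma$ are eigenvectors with the same constant eigenvalue. These vectors span $T_\C$, and the claim follows.

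Now let $\mu:T\to T^\perp$ be equivariant. By the claim, $\mu^*q=s\,q$ for some $s\in\R$. Since $T^\perp$ has only one positive direction and $m\geqslant2$, we have $s=0$. The image of $\mu$ is then isotropic, hence of dimension at most one, and $\mu=0$ by \eqref{eq flat}. By adjunction, there is no non-zero equivariant map $T^\perp\to T$ either.

The orthogonal projection $p_T$ onto $T$ is therefore a central idempotent of the algebra $\End_\Gamma(V_\C)$. This algebra is defined over $\Q$ and has finitely many central idempotents, so $p_T$ has algebraic entries. By the claim, a Galois conjugate of $p_T$ acts on $T_\C$ by $0$ or $1$. Since it has the same rank as $p_T$, it is either orthogonal or equal to $p_T$. So the conjugates of $p_T$ are pairwise orthogonal, and their number is at most $\dim V/\dim T$.

(2) Let $V_1\subset V_\C$ be the span of all common eigenvectors of $\Gamma$. It is defined over $\Q$ and contains $T_0$. If $x$ is such an eigenvector, \eqref{eq flat} shows that $x$ and $\overline x$ are orthogonal to $\sigma$. Hence $V_1\subset T^\perp_\C$. On $T^\perp\subset P^\perp\cap T_0^\perp$, the form $q$ is negative semi-definite with kernel $T_0$. So $T_0$ is the kernel of $q$ on $V_1\cap V$, and it is rational. A primitive generator is invariant up to sign.
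\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
If $T_0\neq0$, take $\alpha=v$. If $T_0=0$, then $T^\perp$ contains a positive vector, and by density it contains one defined over the field of Proposition \ref{prop field}(1). The bound on the degree follows from $\dim T\geqslant\Var(\pi)+2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor main}]
We have seen that $\omega\geqslant0$ when $\Var(\pi)\geqslant2$, which is (1). A rational curve lifts to $\tB$. If $f$ is non-constant on it, then $\LL$ has negative degree on it, being the pullback of $\mathcal O(-1)$. So (2) follows from (1). Finally, (3) holds because the class $\alpha$ of Theorem \ref{thm main} has algebraic coordinates.
\end{proof}

\section{Hyperbolicity of the base}\label{section hyp}

We first recall a standard consequence of the curvature properties of the Bergman metric.

\begin{lem}\label{lem general type}
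Let $X$ be a projective manifold with an equivariant, generically immersive holomorphic map from $\widetilde X$ to the domain of a space of signature $(2,m)$. Then $X$ is of general type.
\end{lem}

\begin{proof}
The Hodge bundle $\LL$ is nef and big. Where the map is an immersion, $\omega$ is a Kähler metric with non-positive bisectional curvature and with holomorphic sectional curvature bounded above by a negative constant. So $i\ddbar\log\omega^{\dim X}\geqslant s\,\omega$ there, for some $s>0$. The local weights $\log\omega^{\dim X}$ are bounded above, so this inequality extends to $X$ in the sense of currents. Hence $K_X-s\LL$ is pseudo-effective, and $K_X$ is big.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm hyp}]
An entire curve in $B$ lifts to $\tB$, and by Liouville's theorem the lift lies in a fiber of $f_0$. If $f_0$ is generically immersive, (1) thus follows from Lemma \ref{lem general type}. In case (i) of Theorem \ref{thm main}, $f$ itself takes its values in a bounded domain. If $f$ is moreover an immersion, there is no entire curve, and $B$ is Kobayashi hyperbolic by Brody's theorem. It remains to treat the case $T_0=\R v$, with $v$ integral.

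After a finite étale cover, $\Gamma$ fixes $v$ and acts on the lattice $\Lambda_v:=(\Lambda\cap v^\perp)/(\Lambda\cap\R v)$ through a torsion-free group $\Gamma_v$. This group acts freely and properly on the domain $\mathcal D_v\supset\mathcal D$ of $\Lambda_v$, so $f_0$ descends to a map $B\to\Gamma_v\backslash\mathcal D_v$. Let $g:B\to X$ be the first map of its Stein factorization. By Lemma \ref{lem general type}, a smooth projective model of $X$ is of general type.

Suppose that a fiber $Y$ of $g$ is a smooth curve, and let $\widetilde Y$ be a component of its preimage in $\tB$. On $\widetilde Y$ we can take $\sigma=\sigma_0+tv$, with $t$ a holomorphic function. The group $\pi_1(Y)$ acts trivially on $\Lambda_v$. So $\gamma\in\pi_1(Y)$ acts on $v^\perp$ by $x\mapsto x+m_\gamma(x)v$, for a homomorphism $m:\pi_1(Y)\to\Lambda_v^*$. It follows that $dt$ is a holomorphic one-form on $Y$, with periods $m_\gamma(\sigma_0)$.

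\medskip
(1) We may assume that $\rk f_0=\dim B-1$. The general fiber $Y$ of $g$ is then a smooth curve with $dt\neq0$, so its genus is positive. Suppose that the genus is one. The periods of $dt$ form a lattice in $\C$, so the image of $m$ is a group $\Z m_1\oplus\Z m_2$ of rank two. The image of $\pi_1(Y)$ in $\Gamma$ is normal and does not depend on the general fiber. So this group of rank two is $\Gamma$-invariant and independent of $\widetilde Y$.

The function $\tau:=m_1(\sigma)/m_2(\sigma)$ is finite and non-real over a Zariski open subset of $B$. Up to exchanging $m_1$ and $m_2$, it takes its values in the upper half-plane. By Riemann's extension theorem, it extends to a holomorphic map from $\tB$ to the upper half-plane, equivariant for a homomorphism $\Gamma\to\mathrm{SL}_2(\Z)$. Its composition with the modular function $j$ descends to the compact manifold $B$, so $\tau$ is constant. The vector $(m_1(\sigma),m_2(\sigma))$ therefore spans a constant, hence invariant, line. This contradicts \eqref{eq flat}.

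So the general fiber of $g$ has genus at least two. By the subadditivity of the Kodaira dimension for fibrations in curves \cite{Vie}, $B$ is of general type. Its entire curves are contained in fibers of $g$, hence lie over a proper analytic subset of $X$. Both conclusions descend along the étale cover.

\medskip
(2) Suppose that $f$ is an immersion. Let $\widetilde Y$ be a connected component of positive dimension of a fiber of $f_0$. The function $t$ embeds each germ of $\widetilde Y$ into $\C$, so $\widetilde Y$ is a smooth curve on which $dt$ does not vanish. Its image in the étale cover is a fiber of $g$, hence an elliptic curve. Any two translates of $\widetilde Y$ under the original fundamental group are equal or disjoint. So its image in the original base is a smooth étale quotient of this elliptic curve. The form $\omega$ vanishes on it, since $f_0$ is constant on $\widetilde Y$.
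\end{proof}

\begin{proof}[Proof of Corollary \ref{cor question}]
We may assume that the base $B$ is connected. It is projective by Kodaira's theorem, and $f$ is an immersion because $\omega>0$. If $\dim B\geqslant2$, Theorem \ref{thm hyp}(2) shows that $B$ has no entire curve, and we conclude by Brody's theorem. If $B$ were a curve of genus at most one, then $\Gamma$ would be abelian and $V_\C$ would be an iterated extension of characters. The bundle $\LL$ would then map non-trivially to a flat line bundle, contrary to $\deg\LL>0$.
\end{proof}

\section{Examples}\label{section examples}

The following examples concern variations of Hodge structures. We do not claim that they come from families of hyperkähler manifolds.

\begin{ex}[Curves]
Twistor lines show that Theorem \ref{thm real} fails when $\rk f=1$. It fails even if the Hodge bundle is positive. Let $V=\mathrm{Sym}^4\R^2$ with the form $q(x^4,y^4)=\det(x,y)^4$, which has signature $(3,2)$. On the upper half-plane, set $\sigma(\tau)=(\tau e_1+e_2)^4$. Then $q(\sigma)=0$ and $h(\sigma)=16\,(\mathrm{Im}\,\tau)^4$. This defines a VHS of K3-type with $\omega>0$ and $T=V$ on every compact curve of genus at least two.
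\end{ex}

\begin{ex}[Non-Kähler bases]
In signature $(3,4)$, the split real group $\mathrm G_2$ acts properly and transitively on $D$, see \cite{KY}. If $\Gamma$ is a torsion-free cocompact lattice in this group, then $\Gamma\backslash D$ is a compact complex manifold of dimension five. The identity of $D$ defines on it a VHS with $\rk f=5$ and $T=V$. Thus, unlike Déev's theorem, Theorem \ref{thm real} does not extend to arbitrary compact complex bases.
\end{ex}

\begin{ex}[The isotropic case]
Let $\Lambda_0=\Z[i]^2$ with the anisotropic form $2|x|^2-6|y|^2$. A torsion-free subgroup $\Gamma_0$ of finite index in its special unitary group acts cocompactly on the disk $\Delta$. Write $\Lambda_0\otimes\C=E'\oplus E''$ for the eigenspaces of multiplication by $i$. Then $\Delta$ parametrizes the $h$-positive lines $\C\sigma(z)\subset E'$. The planes $F_z:=\C\sigma(z)\oplus(E''\cap\sigma(z)^\perp)$ define a polarized family of abelian surfaces over $\Gamma_0\backslash\Delta$, with Lie algebras $(\Lambda_0\otimes\C)/F_z$. Its total space $B$ is a projective threefold.

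Let $\Lambda$ be the sum of $\Lambda_0$ and a hyperbolic plane with isotropic vector $v$. As $F_z\perp\sigma(z)$, the formula
\[f(z,x)=[\sigma(z)+q(x,\sigma(z))\,v],\qquad x\in(\Lambda_0\otimes\C)/F_z,\]
defines a holomorphic map on $\tB$. It is equivariant for $\Gamma_0\ltimes\Lambda_0$, where $\Lambda_0$ acts on $\Lambda$ by Eichler transvections. This integral VHS has $\rk f=2$ and $T^\perp=\R v$, so no class of positive square stays of type $(1,1)$.
\end{ex}

\end{document}
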